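# Exotic Holonomy from Minimal Rational Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal rational curves through a general point of a uniruled projective manifold single out a cone in the tangent space. We show that every complex exotic symplectic holonomy group, from $H_3$ and $H_{1,2}$ up to $E_7$, is the holonomy of a torsion free connection determined by these cones. This contradicts a published flatness theorem of Hwang and Li. The same construction gives fourfolds whose cones are all projectively equivalent but admit no local infinitesimal symmetry.

We also prove a converse. In dimension at least eight, minimal rational curves with a cone of this type always define a torsion free connection, and we determine exactly which connections occur.

## §0 Introduction

An irreducible holonomy group of a torsion free, not locally symmetric connection is called *exotic* if it is missing from Berger's list [Ber]. The first examples were found by studying rational curves. Bryant [Br2] obtained the group $H_3\subset Gl(4,\mathbb C)$ on moduli spaces of rational contact curves. Chi and Schwachhöfer [CS] examined the moduli space of all rational curves with normal bundle $\mathcal O(2)\oplus\mathcal O(2)$ in a threefold, and were led to a further exotic group $H_{1,2}\subset Gl(6,\mathbb C)$. They showed, however, that the natural structure on that moduli space is locally symmetric whenever it is torsion free. The remaining exotic symplectic groups were found in [CMS] and [MS], and their connections were classified locally by Cahen and Schwachhöfer [CaS].

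We ask whether these connections are produced by rational curves on *projective* manifolds. Our curves will lie in the manifold which carries the connection. Everything is holomorphic, and holonomy means restricted holonomy.

Let $X$ be a projective manifold. An irreducible component $\mathcal K$ of the space of rational curves on $X$ is a *family of minimal rational curves* if its members through a general point $x$ form a non-empty complete family. Their tangent directions form the *variety of minimal rational tangents* $\mathcal C_x\subset\mathbb PT_xX$. We say that $\mathcal K$ is *of type* $Z\subset \mathbb PV$ if $\mathcal C_x$ is projectively equivalent to $Z$ for general $x$. The $\mathcal C_x$ then define a $G$-structure on a Zariski open subset of $X$, called the *cone structure* of $\mathcal K$. See [H3] for a survey.

We now describe the groups. Let $\mathfrak s$ be a simple Lie algebra not of type $A$ or $C$, with adjoint group $S$, Borel subgroup $B$, root vectors $e_\beta$ and highest root $\lambda$. Exactly one simple root $\alpha_0$ is not orthogonal to $\lambda$. It is long and has coefficient 2 in $\lambda$. The coefficient of $\alpha_0$ defines a grading
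$$\mathfrak s=\mathfrak s^{-2}\oplus\mathfrak s^{-1}\oplus\mathfrak s^0\oplus\mathfrak s^1\oplus\mathfrak s^2 .$$
The bracket gives a symplectic form $\omega$ on $V:=\mathfrak s^{-1}$, and $\mathfrak s^0$ acts on $V$ as $\mathfrak g=\mathbb C\cdot Id\oplus\mathfrak h$ with $\mathfrak h\subset\mathfrak{sp}(V)$. Let $H\subset G$ be the corresponding connected groups, and put $\dim V=2n$. The closed $H$-orbit $Z\subset\mathbb PV$ is the *subadjoint variety*.

| $\mathfrak s$ | $\mathfrak h$ | $V$ | $Z$ |
|---|---|---|---|
| $G_2$ | $\mathfrak{sl}_2$ | $S^3\mathbb C^2$ | twisted cubic |
| $\mathfrak{so}_{m+4},\ m\ge3$ | $\mathfrak{sl}_2\oplus\mathfrak{so}_m$ | $\mathbb C^2\otimes\mathbb C^m$ | $\mathbb P^1\times Q^{m-2}$ |
| $F_4$ | $\mathfrak{sp}_6$ | $\mathbb C^{14}$ | $LG(3,6)$ |
| $E_6$ | $\mathfrak{sl}_6$ | $\Lambda^3\mathbb C^6$ | $Gr(3,6)$ |
| $E_7$ | $\mathfrak{so}_{12}$ | $\mathbb C^{32}$ | spinor variety |
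| $E_8$ | $\mathfrak e_7$ | $\mathbb C^{56}$ | $E_7/P_7$ |

By [MS], these $H$ are all the complex exotic symplectic holonomies. The first is $H_3$, and $m=3$ gives $H_{1,2}$.

**Theorem 0.1.** *For every entry of the table there is a rational projective manifold $X$ with a family of minimal rational curves of type $Z$, whose cone structure has a unique torsion free connection. This connection has holonomy $H$ and is not locally symmetric. One can obtain $X$ from the bundle $\mathbb P(\mathcal O\oplus\mathcal O(2))$ over $\mathbb PV$ by two blow-ups.*

Hwang and Li [HL1] state that, if $\dim X\geq5$, a torsion free irreducible $G$-structure defined by minimal rational curves is locally symmetric, and that it is flat when $Z$ is subadjoint. Accordingly, the non-flat connections of [CaS] have been regarded as not arising from minimal rational curves; see [ČN]. Theorem 0.1 shows that both statements are incorrect. We do not attempt to locate the faulty step in [HL1]. Instead, we prove Theorem 0.1 by a short explicit calculation which does not depend on the later sections.

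The equivalence problem for families of a fixed type $Z$ was posed by Hwang [H2]. Flatness is known for many $Z$ [H2], [FH]. The non-flat examples of Brion and Fu [BF] are locally homogeneous. Our construction shows that local homogeneity can fail completely.

**Theorem 0.2.** *Every compact Riemann surface of genus at least two has a non-degenerate embedding $Z\subset\mathbb P^3$ with the following property. There is a rational projective fourfold with a family of minimal rational curves of type $Z$ whose cone structure has no non-zero local infinitesimal automorphism.*

For the converse to Theorem 0.1, we return to subadjoint $Z$.

**Theorem 0.3.** *Let $\dim X\ge8$. Then the cone structure of any family of minimal rational curves of subadjoint type is torsion free, and the holonomy of its connection is contained in $H$.*

Such connections have the following local models. Let $Y=S\cdot[e_\lambda]\subset\mathbb P\mathfrak s$ be the *adjoint variety*. It has dimension $2n+1$, and its contact distribution $D$ carries an invariant field of cones of type $Z$. An element $0\neq a\in\mathfrak s$ defines a vector field on $Y$, again denoted by $a$. This field is transverse to $D$ on
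$$Y_a=\{[x]\in Y\mid (a,x)\ne0\},$$
where $(\ ,\ )$ is a fixed multiple of the Killing form. Hence each local quotient of $Y_a$ by $T_a:=\exp(\mathbb Ca)$ inherits a cone structure of type $Z$, which we call $M_a$.

By Theorems A and B of [CaS] and their construction, $M_a$ has a torsion free connection with holonomy in $H$, and every cone structure of type $Z$ with such a connection is locally equivalent to some $M_a$. The element $a$ is determined up to scaling and automorphisms of $\mathfrak s$.

Call $a$ *admissible* if, after conjugation and scaling, there is a dominant element $\xi$ of the Cartan subalgebra with
$$\alpha_0(\xi)>0$$
such that either

1. $a=\xi$, all roots take integer values on $\xi$, and the values of the long roots have no common factor; or
2. $a$ is nilpotent and belongs to an $\mathfrak{sl}_2$-triple with semisimple element $\xi$, where $[\xi,a]=2a$.

**Theorem 0.4.** *The structure $M_a$ is equivalent, on some open set, to the cone structure of a family of minimal rational curves on a projective manifold $X$ if and only if $a$ is admissible. Every such equivalence is induced by a dominant rational map $Y\dashrightarrow X$.*

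Theorems 0.3 and 0.4 together classify the cone structures of minimal rational curves of subadjoint type in dimension at least eight.

Our calculations use one algebraic fact [CaS, §2.2]. With suitable normalizations, there is a surjective $H$-equivariant map $\circ:S^2V\to\mathfrak h$ such that, for $k\in\mathfrak h$ and $v,p,q\in V$,
$$(k,p\circ q)=\omega(kp,q),\qquad (v\circ p)q-(v\circ q)p=2\omega(p,q)v-\omega(v,p)q+\omega(v,q)p.\tag{0-1}$$

In §1 we collect facts about cone structures and rational curves. In §2 we prove Theorems 0.1 and 0.2. In §3 we compute the intrinsic torsion and prove Theorem 0.3. In §4 we realize every admissible $a$ by a geometric quotient of an open subset of $Y$, and in §5 we show that no other $a$ occurs. Finally, §6 combines these results and discusses the two lowest dimensions, including the question on Pfaffian systems raised in [CS].

## §1 Cone structures and minimal rational curves

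For a closed submanifold $Z\subset\mathbb PV$, let $\hat Z\subset V\setminus0$ be its cone, and let $T_v\subset V$ be the tangent space of $\hat Z$ at $v$. If $V$ is symplectic, $Z$ is called *Legendrian* when every $T_v$ is Lagrangian. Subadjoint varieties are Legendrian, with $T_v=\mathfrak g\cdot v$.

**Definition 1.1.** A *cone structure of type $Z$* on a manifold $M$ is a fiber subbundle $\mathcal C\subset\mathbb PTM$ which is locally given by $\theta\in\hat Z$ for a $V$-valued coframe $\theta$.

If $Z$ is subadjoint, the stabilizer of $\hat Z$ has identity component $G$, so a cone structure is locally a $G$-structure. The torsions of two connections on it differ by an element in the image of the Spencer map
$$Sp:V^*\otimes\mathfrak g\to\Lambda^2V^*\otimes V,\qquad Sp(A)(p,q)=A(p)q-A(q)p .$$
This map is injective, since $\mathfrak g$ is not on the list of irreducible algebras with non-zero prolongation [KN]; compare [CS, Lemma 3.9]. Thus there is at most one torsion free connection. It exists if and only if the torsion of an arbitrary connection lies in the image of $Sp$.

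The following facts are standard; see [Ke], [HM2] and [H1, §1].

**Proposition 1.2.** *Let $\mathcal K$ be a family of minimal rational curves of type $Z$, where $Z$ is smooth of dimension $d$. Let $\mathcal U\to\mathcal K$ be the universal $\mathbb P^1$-bundle and $\mu:\mathcal U\to X$ the evaluation map. There is a dense Zariski open set $X^\circ\subset X$ with these properties.*

1. *The tangent map identifies $\mu^{-1}(X^\circ)$ with $\mathcal C|_{X^\circ}$.*
2. *Every member $f:\mathbb P^1\to X$ meeting $X^\circ$ is an immersion, and*
$$f^*TX\cong\mathcal O(2)\oplus\mathcal O(1)^d\oplus\mathcal O^{\dim X-d-1}.$$
*At points of $X^\circ$, the fiber of the positive part $\mathcal O(2)\oplus\mathcal O(1)^d$ is the tangent space $T_{f'}$ of the cone.*
3. *$\mathcal K$ is smooth at such a member, with tangent space $H^0(N)$, where $N$ is the normal bundle. The map $\mu$ is a submersion along the member, and its fiber through $y\in\mathbb P^1$ has tangent space $H^0(N(-y))$.*

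We shall recognize minimal rational curves by a dimension count.

**Lemma 1.3.** *Let $\mathcal F$ be an irreducible algebraic family of rational curves of anticanonical degree $d+2$ on a projective manifold $X$. Suppose that its members through a general point form a non-empty complete family of dimension $d$. Then $\mathcal F$ is dense in a family $\mathcal K$ of minimal rational curves, and $\mathcal K$ has no other members through a general point.*

*Proof.* A general member of $\mathcal F$ is free, so the component $\mathcal K$ containing $\mathcal F$ has dimension $\dim X+d-1=\dim\mathcal F$ [Kol, Chapter II]. Hence $\mathcal K\setminus\mathcal F$ has smaller dimension. The members of $\mathcal K$ through a general point form a set of pure dimension $d$, in which those of $\mathcal F$ are therefore dense. They are also closed, by hypothesis. ∎

**Examples 1.4.**

1. Blow up $\mathbb P(V\oplus\mathbb C)$ along $Z\subset\mathbb PV$. The lines meeting $Z$ give a family of type $Z$ with flat cone structure [H2]. The construction in §2 is a twisted version of this one.

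2. The adjoint variety $Y$ has Picard group $\mathbb Z\cdot\mathcal O(1)$. Its lines are minimal rational curves of anticanonical degree $n+1$, and Proposition 1.2 holds on all of $Y$. Their directions at $x$ form the copy of $Z$ in $\mathbb PD_x$ [H1], [LM]. We call the union of the lines through $x$ the *star* $St(x)$. The star of $[e_{-\lambda}]$ consists of the lines joining this point to $Z\subset\mathbb P\mathfrak s^{-1}$. Thus
$$[e_{-\alpha_0}]\in St([e_{-\lambda}])\subset\mathbb P(\mathfrak s^{-1}\oplus\mathfrak s^{-2}).\tag{1-1}$$

**Lemma 1.5.** *If $x\in Y_a$ and $\ell$ is a line through $x$, then the vector field $a$ is nowhere tangent to $\ell$. In particular, it has no zero on $St(x)$.*

*Proof.* The value of $a$ at $x$ lies outside $D_x$, hence outside the positive part of $TY|_\ell$. The quotient by the positive part is a trivial bundle, so the image of $a$ in it vanishes nowhere. ∎

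## §2 An explicit construction

Let $(V,\omega)$ be any symplectic vector space of dimension $2n\geq4$, and let $Z\subset\mathbb PV$ be any connected closed Legendrian submanifold.

Write the points of the total space of $\mathcal O(2)\to\mathbb PV$ as $[v:t]$, where $v\ne0$ and $(v,t)\sim(cv,c^2t)$. Let $X_0=\mathbb P(\mathcal O\oplus\mathcal O(2))$ be its compactification, and place $Z$ in the zero section. The normal space of $Z$ at $[z:0]$ is $(V/T_z)\oplus\mathbb C$. Since $\omega(T_z,z)=0$, it contains the hyperplane
$$\{(w,2\omega(w,z))\mid w\in V/T_z\},$$
and this definition is compatible with rescaling $z$.

Let $X_1$ be the blow-up of $X_0$ along $Z$. The hyperplanes define a submanifold $\Sigma$ of the exceptional divisor, of codimension two in $X_1$. Let $X$ be the blow-up of $X_1$ along $\Sigma$. It is a rational projective manifold of dimension $2n$.

**Proposition 2.1.** *$X$ has a family of minimal rational curves of type $Z$. In the local coordinates $v\mapsto[v:1]$, its cone structure is given by the coframe*
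$$\theta=dv+\omega(v,dv)\,v.\tag{2-1}$$

*Proof.* Fix a general point $x=[v:t]$. On the $\mathbb P^1$-bundle $\mathbb P(\mathcal O\oplus\mathcal O(-1))$ over $Z$ define
$$F_x([r:z])=[\,rv+z\ :\ r^2t+2r\,\omega(v,z)\,]\in X_0.\tag{2-2}$$
Each fiber is mapped to a curve through $x$ which projects isomorphically onto a line in $\mathbb PV$.

We claim that the ideal of $Z$ pulls back to the ideal of the divisor $\{r=0\}$. The variety of triples consisting of two distinct points of $Z$ and a point on their secant has dimension $2n-1$. So only finitely many such pairs have a secant through the general point $[v]$. For general $t$, the last coordinate of (2-2) is non-zero at the corresponding points with $r\neq0$. Hence $F_x^{-1}(Z)=\{r=0\}$. Moreover, the tangent variety of $Z$ has dimension at most $2n-2$, so $v\notin T_z$ for all $z\in\hat Z$. The normal velocity $(v,2\omega(v,z))$ at $r=0$ is therefore non-zero, which proves the claim.

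Thus $F_x$ lifts to $X_1$. By the formula for the velocity, the lift maps $\{r=0\}$ into $\Sigma$. As $\Sigma$ lies in the exceptional divisor, its ideal also pulls back to that of $\{r=0\}$. So $F_x$ lifts to $X$.

The curves have anticanonical degree $2n+2$ in $X_0$. The two centers have codimensions $n+1$ and $2$, so the degree in $X$ is
$$2n+2-n-1=n+1=\dim Z+2.$$

Let $\mathcal F$ be the family of all these curves, as $x$ varies. Replacing $(v,t)$ by $(v+sz,\ t+2s\omega(v,z))$ does not change the curve belonging to $[z]$. Hence the members of $\mathcal F$ through a general $x$ are exactly those given by $F_x$. They are parametrized by $Z$.

For $t=1$, the curve belonging to $[z]$ is given in our coordinates by
$$s\mapsto\frac{v+sz}{\sqrt{1+2s\,\omega(v,z)}}.$$
Its tangent vector at $s=0$ is $z-\omega(v,z)v$, on which $\theta$ takes the value $z$. The form $\theta$ is a coframe, since $y\mapsto y+\omega(v,y)v$ is a symplectic transvection. Lemma 1.3 now gives the result. ∎

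From now on we label tangent vectors by their $\theta$-components $p,q\in V$. Then $dv(p)=p-\omega(v,p)v$, and differentiating (2-1) gives
$$d\theta(p,q)=2\omega(p,q)v-\omega(v,p)q+\omega(v,q)p.\tag{2-3}$$
This is the right hand side of the second identity in (0-1).

**Proposition 2.2.** *Let $Z$ be subadjoint. Then the $\mathfrak h$-valued form*
$$\eta=-\,v\circ\theta$$
*defines a torsion free connection on $V$ preserving the cone structure (2-1). Its curvature is $-\frac12R_{v\circ v}$, where*
$$R_\rho(p,q)=2\omega(p,q)\rho+p\circ\rho q-q\circ\rho p .$$
*Its holonomy is $H$, and it is not locally symmetric.*

*Proof.* Equations (0-1) and (2-3) give $d\theta+\eta\wedge\theta=0$. Put $\rho=v\circ v$. From (2-3) and the formula for $dv$,
$$d\eta(p,q)=-2\omega(p,q)\rho+2\omega(v,p)\,v\circ q-2\omega(v,q)\,v\circ p.$$
By (0-1), $(v\circ p)v=\rho p-3\omega(v,p)v$. The equivariance of $\circ$ now yields
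$$\begin{aligned}2[v\circ p,v\circ q]&=((v\circ p)v)\circ q-((v\circ q)v)\circ p+v\circ\big((v\circ p)q-(v\circ q)p\big)\\&=\rho p\circ q-\rho q\circ p+2\omega(p,q)\rho-4\omega(v,p)\,v\circ q+4\omega(v,q)\,v\circ p.\end{aligned}$$
Therefore $d\eta+\eta\wedge\eta=-\frac12R_\rho$.

The curvature vanishes to second order at the origin, so its second covariant derivative there is its Hessian. Since $V\circ V=\mathfrak h$, the holonomy algebra contains $R_\rho(p,q)$ for *all* $\rho\in\mathfrak h$. These elements span an ideal of $\mathfrak h$. By (0-1),
$$(k,R_\rho(p,q))=\omega\big((2(k,\rho)-k\rho-\rho k)p,\ q\big).$$

If the ideal were proper, its orthogonal complement would contain an element $k\neq0$ of a Cartan subalgebra of $\mathfrak h$. Then $k\rho+\rho k$ would be a scalar for every $\rho\in\mathfrak h$. Taking $\rho=k$ shows that $k^2$ is a non-zero scalar. Taking $\rho$ in the Cartan subalgebra then shows that $\mathfrak h$ has rank one. But in that case $V=S^3\mathbb C^2$, on which $k^2$ is not a scalar.

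So the holonomy is $H$. The curvature vanishes at the origin but not identically, hence it is not parallel. ∎

By analyticity, the last two assertions hold on every connected open subset of $V$. The torsion free connection is unique by §1, so it descends to a Zariski open subset of $X$. This proves Theorem 0.1.

**Proposition 2.3.** *If only finitely many projective transformations preserve $Z$, then the cone structure (2-1) has no non-zero local infinitesimal automorphism.*

*Proof.* Let $\phi$ belong to the local flow of an infinitesimal automorphism. Then $\phi^*\theta=f\theta$ for a function $f$ close to 1. Differentiating and using (2-3), we find a 1-form $\gamma$ with
$$\omega(p,q)\,\big(f^2\phi(v)-fv\big)=\gamma(p)q-\gamma(q)p .$$
The vector in parentheses thus lies in every symplectic 2-plane of $V$, and so it vanishes. Hence $\phi(v)=v/f$. Modulo $v$, the equation $\phi^*\theta=f\theta$ now reads $dv/f\equiv f\,dv$. So $f=1$, and $\phi$ is the identity. ∎

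Every compact Riemann surface has a Legendrian embedding in $\mathbb P^3$ [Br1]. A plane Legendrian curve is a line. So in genus at least two the image is non-degenerate and has a finite projective stabilizer. Theorem 0.2 follows from Propositions 2.1 and 2.3.

## §3 The intrinsic torsion

For the rest of the paper, $Z$ is subadjoint. The following notion is a form of the characteristic conic connection of Hwang and Mok [HM1], [HM2]. Its relation to torsion is studied in [HL2] and [ČN], and Kostant's theorem was applied to the torsion of these $G$-structures in [ČSa]. We give a direct proof of what we need.

**Definition 3.1.** Consider a holomorphic family of curves tangent to a cone structure $\mathcal C$, with exactly one curve in each direction of $\mathcal C$. It is called *characteristic* if, for every member $c$ and every $w\in T_{c'(0)}$, there is a variation of $c$ through members whose variation field $J$ satisfies $J(0)=w$ and $J(s)\in T_{c'(s)}$ for all $s$.

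Minimal rational curves form a characteristic family on $X^\circ$. Indeed, by Proposition 1.2, $w$ extends to a section of the positive part of $f^*TX$, and deformations of $f$ are unobstructed. For the same reason, the images of the lines of $Y$ form a characteristic family on $M_a$.

Let
$$\Xi=\{\sigma\in\Lambda^2V^*\otimes V\mid\sigma(v,T_v)\subset T_v\text{ for all }v\in\hat Z\}.$$

**Lemma 3.2.** *Locally, the curves of a characteristic family are geodesics of a $G$-connection whose torsion takes values in $\Xi$. A cone structure of type $Z$ has at most one characteristic family.*

*Proof.* The family and the geodesics of an arbitrary $G$-connection define two line fields on $\mathcal C$. Over each point, their difference is a section of $TZ\otimes\mathcal O(1)$. Changing the connection by $A\in V^*\otimes\mathfrak g$ changes this section, up to sign, by $v\mapsto A(v)v \bmod v$.

Now $Z$ is a product of Hermitian symmetric spaces, one for each simple ideal $\mathfrak h_i$ of $\mathfrak h$. So $TZ$ is a sum of irreducible homogeneous bundles $E_i$. By the Borel–Weil theorem, $H^0(E_i\otimes\mathcal O(1))$ is irreducible, and the non-zero map to it from $V^*\otimes\mathfrak h_i$ is onto. We can therefore choose the connection so that the two line fields agree.

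Parametrize the variation $c(s,r)$ of Definition 3.1 affinely in $s$. The torsion $\sigma$ satisfies $\sigma(c',J)=\nabla_sJ-\nabla_rc'$. The first term lies in $T_{c'}$ because this subspace is parallel along $c$. The second lies in $T_{c'}$ because the cone is parallel. Hence $\sigma\in\Xi$.

If two characteristic families are given, the difference $A$ of the resulting connections satisfies $Sp(A)\in\Xi$. Since $A(w)v\in T_v$ for all $w$, this means that $A(v)$ preserves $T_v$. The Gauss map of the smooth non-linear variety $Z$ is finite, and it is equivariant, so it is an immersion. Thus $A(v)v\in\mathbb Cv$, and the two families coincide. ∎

**Lemma 3.3.** *If $\mathfrak s\neq\mathfrak{so}_7$, then $\Xi$ is contained in the image of $Sp$.*

*Proof.* Let $\sigma\in\Xi$ and put $\tau(p,q,r)=\omega(\sigma(p,q),r)$. Since $T_v$ is Lagrangian,
$$\tau(v,w,w')=0\qquad\text{for }v\in\hat Z,\ w,w'\in T_v.\tag{3-1}$$
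For $A,A'\in\mathfrak g$, apply (3-1) to the translate of $(v,A'v,v)$ by $\exp(tA)$ and differentiate. This gives $\tau(Av,A'v,v)+\tau(v,AA'v,v)=0$. Skew-symmetrizing in $A,A'$ and using (3-1) again, we get $\tau(Av,A'v,v)=0$. Hence the alternation $\tau'\in\Lambda^3V^*$ of $\tau$ also satisfies (3-1).

Let $\mathfrak n=\mathfrak s^{-1}\oplus\mathfrak s^{-2}$. We use Kostant's theorem [Kos] in the following form. If $L$ is an irreducible $\mathfrak s$-module of highest weight $\nu$, then $H_k(\mathfrak n,L)$ is generated as an $\mathfrak s^0$-module by the cycles
$$e_{-\beta_1}\wedge\dots\wedge e_{-\beta_k}\otimes l_{u\nu}.$$
Here $u=s_{i_1}\cdots s_{i_k}$ runs over the Weyl group elements of length $k$ for which all the roots $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$ involve $\alpha_0$, and $l_{u\nu}$ is a vector of weight $u\nu$. Necessarily $\beta_1=\alpha_0$ and $\beta_2=\alpha_0+\alpha_j$, where $\alpha_j$ is adjacent to $\alpha_0$. Put $v=e_{-\alpha_0}\in\hat Z$.

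First take $k=3$ and $L=\mathbb C$. If $\mathfrak s$ is neither $\mathfrak{so}_7$ nor $G_2$, every neighbor of $\alpha_0$ is long. Then $\beta_3$ is either $\alpha_0+\alpha_i$ or $\alpha_0+\alpha_j+\alpha_i$. In both cases $\beta_3-\alpha_0$ is a root of $\mathfrak h$. So every generating cycle has the form $v\wedge w\wedge w'$ with $w,w'\in T_v$. The cocycle $\tau'$ on $\mathfrak n$ vanishes on these cycles and their $H$-translates. It is therefore exact, that is,
$$\tau'\in V^*\wedge\omega.\tag{3-2}$$
For $G_2$, (3-2) is automatic because $\dim V=4$.

Now take $k=2$ and $L=\mathfrak s$. A 2-cochain of degree one on $\mathfrak n$ with values in $\mathfrak s$ is a pair $(\sigma,\gamma)$, where $\gamma\in Hom(V\otimes\mathfrak s^{-2},\mathfrak s^{-2})=V^*$. Its differential lies in $\Lambda^3V^*\otimes\mathfrak s^{-2}$ and is a combination of $\tau'$ and $\gamma\wedge\omega$ with non-zero coefficients. By (3-2), we can choose $\gamma$ so that $(\sigma,\gamma)$ is a cocycle.

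The generating cycles are $v\wedge w\otimes e_{\lambda-\alpha_0}$ with $w=e_{-\alpha_0-\alpha_j}\in T_v$. Since $e_{\lambda-\alpha_0}$ is a multiple of $[e_\lambda,v]$, the cocycle pairs with such a cycle to a multiple of $\tau(v,w,v)=0$. The same holds for all $H$-translates. So the cocycle is exact, and
$$\sigma=Sp(A)+\omega\otimes b\qquad\text{for some }A\in V^*\otimes\mathfrak g,\ b\in V.$$
Finally, by (0-1), $2\,\omega\otimes b$ is the image under $Sp$ of $p\mapsto b\circ p+\omega(b,p)Id$. ∎

*Proof of Theorem 0.3.* By Lemmas 3.2 and 3.3, the cone structure has a torsion free connection. A local representative $\omega$ of its conformal symplectic structure satisfies $\nabla\omega=\gamma\otimes\omega$ for a 1-form $\gamma$. Hence $d\omega=\gamma\wedge\omega$ and $d\gamma\wedge\omega=0$. Since the dimension exceeds four, $d\gamma=0$. So locally a multiple of $\omega$ is parallel, and the holonomy lies in $H$. ∎

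## §4 Quotients of adjoint varieties

To make $M_a$ projective, we need a separated quotient by $T_a$ of an open subset of $Y$ which contains the whole star of a general point. The next two lemmas decide when this is possible.

For a dominant $\xi\neq0$, let $\mathfrak s_{\ge0}$, $\mathfrak s_{>0}$, etc. denote the sums of the eigenspaces of $ad\,\xi$ with eigenvalues in the indicated range.

**Lemma 4.1.** *Let $x$ lie in the open $B$-orbit of $Y$.*

1. *If $\alpha_0(\xi)>0$, then $St(x)$ does not meet $\mathbb P\mathfrak s_{\ge0}$.*
2. *If $\alpha_0(\xi)=0$, then $St(x)$ contains a point of $\mathbb P\mathfrak s_{\ge0}$ whose orbit under $\exp(\mathfrak s_{>0})$ has dimension at least two.*

*Proof.* Since $B$ preserves $\mathfrak s_{\geq0}$ and $\mathfrak s_{>0}$, we may take $x=[e_{-\lambda}]$. If $\alpha_0(\xi)>0$, then $St(x)\subset\mathbb P\mathfrak s_{<0}$ by (1-1).

If $\alpha_0(\xi)=0$, take the point $[e_{-\alpha_0}]$. Let $\beta$ be the sum of the simple roots along a path in the Dynkin diagram from $\alpha_0$ to a simple root which is positive on $\xi$. Then $\beta\ne\lambda$, both are positive on $\xi$, and both $\beta-\alpha_0$ and $\lambda-\alpha_0$ are roots. So $e_\beta$ and $e_\lambda$ move the point in independent directions. ∎

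**Lemma 4.2.** *Let $g\ne1$ lie in the maximal torus of $S$. If $\beta(g)\neq1$ for some long root $\beta$, then $g$ has no fixed point on the star of a general point. Otherwise $g$ has a fixed point on every star.*

*Proof.* If $g$ fixes $y\in St([x])$, then $[x]$ and $[gx]$ both lie in $St(y)$. By (1-1) this forces $(x,gx)=0$. Now take $x=e_\beta+\beta^\vee-e_{-\beta}$, where $[e_\beta,e_{-\beta}]=\beta^\vee$. This is a nilpotent element of the $\mathfrak{sl}_2$ of a long root, so $[x]\in Y$. For it, $(x,gx)$ is a non-zero multiple of $2-\beta(g)-\beta(g)^{-1}$. So if $\beta(g)\neq1$, then $(x,gx)\neq0$ for general $[x]\in Y$.

Suppose that $g$ is trivial on all long roots. Its centralizer is then of type $D_r\subset B_r$, $A_2\subset G_2$ or $B_4\subset F_4$. The adjoint variety of the centralizer is fixed by $g$ and has codimension $c=2,2,4$ respectively. It has non-zero intersection number with some Schubert variety of dimension $c$, and hence meets all translates of that variety. It suffices to show that every Schubert variety of dimension $c$ lies in $St([e_\lambda])$.

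The Schubert cells are the orbits $B\cdot[e_\beta]$ with $\beta$ long. Such a cell lies in $St([e_\lambda])$ if $\alpha_0$ has positive coefficient in $\beta$. If $\beta$ is negative, the cell has dimension greater than $n\geq c$. There remain the positive long roots of $\mathfrak h$, whose cells have dimension $ht(\lambda^\vee)-ht(\beta^\vee)$. For $B_r$ this is at least $\min(2r-3,4)\ge3$. For $F_4$ it is at least $8-3=5$. For $G_2$ there are no such roots. ∎

**Proposition 4.3.** *If $a$ is admissible, then $M_a$ is realized by a family of minimal rational curves on a projective manifold.*

*Proof.* We first find a $T_a$-invariant Zariski open set $W\subset Y$ which contains the star of a general point and is a principal $T_a$-bundle over a smooth quasi-projective variety. We use the Hilbert–Mumford criterion and the existence of quotients of stable points [MFK].

Suppose that $a=\xi$, so that $T_a\cong\mathbb C^*$. The stable points of $Y$ are those outside $\mathbb P\mathfrak s_{\ge0}\cup\mathbb P\mathfrak s_{\le0}$. The opposition involution fixes $\alpha_0$, so the dominant conjugate of $-\xi$ is also positive on $\alpha_0$. By Lemma 4.1, a general star therefore consists of stable points. Only finitely many elements of $T_a$ fix a stable point. By the condition on the long roots, no element $g\neq1$ of $T_a$ is trivial on all of them. So by Lemma 4.2 we may take for $W$ the set of stable points with trivial stabilizer.

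Suppose that $a$ is nilpotent, and put $W=Y\setminus\mathbb P\mathfrak s_{\geq0}$. It contains a general star by Lemma 4.1. Let $Sl(2,\mathbb C)$ act on $\mathfrak s$ through the given triple, and identify $T_a$ with the stabilizer of a vector $0\neq e\in\mathbb C^2$. Up to conjugation by $T_a$, the only non-trivial one-parameter subgroups under which $e$ has a limit are the positive multiples of $\xi$. Under these, $y\in\mathfrak s$ has a limit only if $y\in\mathfrak s_{\geq0}$. Hence the open subset
$$Sl(2,\mathbb C)\times_{T_a}W\subset\mathbb C^2\times Y$$
consists of stable points. Its stabilizers are conjugate to finite subgroups of $T_a\cong\mathbb C$, so they are trivial. Its quotient is the required variety $W/T_a$.

In either case, let $X$ be a smooth projective compactification of $W/T_a$, with projection $\pi:W\to X$. The points $x\in Y_a$ with $St(x)\subset W$ form a dense invariant Zariski open set. Let $\mathcal F$ be the family of images of lines through such points.

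By Lemma 1.5, $\pi$ immerses each of these lines $\ell$, and therefore maps it birationally onto its image. The bundle $\pi^*TX|_\ell$ is the quotient of $TY|_\ell$ by a trivial line bundle, so it has degree $n+1$. The members of $\mathcal F$ through $\pi(x)$ are the images of the lines through $x$. Since $\pi_*:D_x\to T_{\pi(x)}X$ is an isomorphism, they form a complete family of dimension $n-1$, whose tangent directions are the cone of $M_a$. Now apply Lemma 1.3. ∎

## §5 Extension of local equivalences

Suppose now that $M_a$ is locally equivalent to the cone structure of a family $\mathcal K$ of minimal rational curves on $X$. Such an equivalence is a submersion $\phi:U\to X^\circ$, defined on a connected open set $U\subset Y_a$, such that
$$\phi_*a=0,\qquad \phi_*\text{ maps the cone in }D_x\text{ onto the cone of }\mathcal K\text{ at }\phi(x).\tag{5-1}$$
The next lemma adapts the continuation argument of Hwang and Mok [HM1] to submersions.

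**Lemma 5.1.** *Let $\ell$ be a line through $x\in U$. The germ of $\phi$ at $x$ extends to a submersion from a neighborhood of $\ell$ to $X$.*

*Proof.* By the uniqueness in Lemma 3.2, $\phi$ maps germs of lines to germs of members of $\mathcal K$. Let $\mathcal L$ be the manifold of lines, with universal family $\mathcal U_{\mathcal L}$ and evaluation map $\mu_{\mathcal L}$. Near $(x,\ell)$, the differential of $\phi$ gives a submersion $\tilde\phi:\mathcal U_{\mathcal L}\to\mathcal U$ with $\mu\circ\tilde\phi=\phi\circ\mu_{\mathcal L}$. It covers a germ of a submersion $\psi:\mathcal L\to\mathcal K$.

Let $N$ and $N'$ be the normal bundles of $\ell$ and $\psi(\ell)$. Both have positive part $\mathcal O(1)^{n-1}$. By Proposition 1.2, for $y\in\ell$ near $x$, the map $\psi_*$ sends $H^0(N(-y))$ isomorphically onto $H^0(N'(-\tilde\phi(y)))$. The subspaces belonging to two distinct points are complementary in $H^0(\mathcal O(1)^{n-1})$. So $\psi_*$ is an isomorphism between the spaces of sections of the two positive parts.

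The map $y\mapsto H^0(N(-y))$ embeds $\mathbb P^1$ in a Grassmannian, and so does the corresponding map for $N'$. The isomorphism $\psi_*$ carries an open part of the first embedded curve into the second. Hence $\tilde\phi|_\ell$ extends to an isomorphism of projective lines. The same holds for all nearby lines, so $\tilde\phi$ extends to a submersion near the whole fiber over $\ell$.

By the identity theorem, the submersion $\mu\circ\tilde\phi$ is locally constant along the fibers of $\mu_{\mathcal L}$. Since $\mu_{\mathcal L}$ is a submersion which embeds the fiber over $\ell$, this map descends to a neighborhood of $\ell$ in $Y$. ∎

We also need the following case of a theorem of Chow [Ch]; see also [Hi]. *If $P\subset S$ is a maximal parabolic subgroup, then every meromorphic function on a connected neighborhood of a compact irreducible curve in $S/P$ is rational.* Our $Y$ is such a space.

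**Proposition 5.2.** *The map $\phi$ extends to a dominant rational map $\Phi:Y\dashrightarrow X$, and $a$ is admissible.*

*Proof.* The extension exists by Lemma 5.1 and Chow's theorem. It is $T_a$-invariant and satisfies (5-1) at a general point. Applying Lemma 5.1 at such a point, we find that
$$\Phi\text{ is a regular submersion near the star of a general point.}\tag{5-2}$$
In particular, its fibers there are curves.

*Step 1: $T_a$ is algebraic.* Let $b\neq0$ lie in the Lie algebra of the Zariski closure of $T_a$. The vector field $b$ is tangent to the fibers of $\Phi$, so $b=fa$ for a rational function $f$. By Lemma 1.5, neither $a$ nor $b$ vanishes anywhere on a general line. So the divisor of $f$ misses that line. Every hypersurface of $Y$ meets every line, hence $f$ is constant.

Thus either $a$ is nilpotent, or after scaling $a=\xi$ is a primitive cocharacter of $S$. In the first case let $\xi$ be the semisimple element of an $\mathfrak{sl}_2$-triple containing $a$.

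*Step 2: $\alpha_0(\xi)>0$.* Embed $X$ in a projective space and write $\Phi=[P_0:\dots:P_N]$, where the $P_i$ are sections of some $\mathcal O(k)$ without a common divisor. They have no common zero where $\Phi$ is regular. We regard them as homogeneous functions on the cone over $Y$. They are all eigenvectors of $T_a$ with one and the same character.

We claim that each $P_i$ may be assumed to be a sum of functions $P$ with
$$P(\exp(t\xi)y)=e^{-mt}P(y),\qquad m\ge0.\tag{5-3}$$
If $a=\xi$, this is arranged by replacing $a$ with $-a$ if necessary. If $a$ is nilpotent, the character is trivial, and each $P_i$ is a sum of highest weight vectors for $\mathfrak{sl}_2$.

Conjugate so that $\xi$ is dominant. For $y\in\mathfrak s_{\ge0}$, the point $\exp(t\xi)y$ tends to the weight zero component $y_0$ of $y$ as $t\to-\infty$. So in (5-3) we have $P(y)=0$ if $m>0$, and $P(y)=P(y_0)$ if $m=0$. The group $\exp(\mathfrak s_{>0})$ does not change $y_0$. Hence $\Phi$, where regular, is constant along the orbits of this group in $Y\cap\mathbb P\mathfrak s_{\geq0}$. If $\alpha_0(\xi)=0$, Lemma 4.1 gives such an orbit of dimension at least two meeting a general star. This contradicts (5-2).

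*Step 3: the long roots.* Suppose that $a=\xi$ and that a prime $p$ divides the values of all long roots on $\xi$. Then $g=\exp(2\pi i\xi/p)\in T_a$ has order $p$ and is trivial on the long roots. By Lemma 4.2, it fixes a point $y$ of a general star.

By (5-2) and Lemma 1.5, the kernel of $\Phi_*$ at $y$ is spanned by $a$. Since $g$ preserves both $a$ and $\Phi$, its differential at $y$ is unipotent. An automorphism of finite order with unipotent differential at a fixed point is the identity. But $S$ acts faithfully on $Y$, so this is a contradiction. ∎

## §6 Summary

Propositions 4.3 and 5.2 prove Theorem 0.4. Combining it with Theorem 0.3 and the local classification of [CaS], we obtain

**Corollary 6.1.** *Let $Z$ be subadjoint and $\dim V\ge8$. The cone structures of families of minimal rational curves of type $Z$ are, near general points, exactly the structures $M_a$ with $a$ admissible. Every projective manifold with such a family is unirational.* ∎

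**Remarks.**

1. Up to conjugation and scaling, there are only countably many admissible elements. There are infinitely many for each $\mathfrak s$, since every dominant integral $\xi$ with $\alpha_0(\xi)=1$ is admissible. If $\mathfrak s$ is simply laced, every regular rational element of the Cartan subalgebra is admissible. In particular, the parameters realized by minimal rational curves are Zariski dense among the parameters of all $E_7$-connections.

2. Theorems 0.1 and 0.4 include dimensions four and six, but Theorem 0.3 does not. In dimension four, Lemma 3.3 still gives a torsion free connection, but we have not excluded holonomy $\mathbb C^*\cdot H_3$. In dimension six, the proof of (3-2) misses exactly one of Kostant's components, namely $S^3\mathbb C^2\otimes\Lambda^3\mathbb C^3\subset\Lambda^3V$. So the intrinsic torsion lies in a bundle of rank four. This is the bundle which Chi and Schwachhöfer found on moduli spaces of rational curves in a threefold [CS, Theorem 0.2].

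3. They also asked which rank two Pfaffian systems on a fivefold correspond, under [CS, Theorem 5.4], to torsion free connections. The answer can be read off from the models of [CaS].

   For $\mathfrak s=\mathfrak{so}_7$, the variety $Y$ consists of the isotropic planes $E\subset\mathbb C^7$, and $D_E=Hom(E,E^\perp/E)$. The fivefold of [CS] parametrizes surfaces with tangent planes $\mathbb C^2\otimes u$, where $u\in\mathbb C^3$ is null. In $M_a$ these are the images of the sets $\{E\mid E\subset F\}$, where $F$ is an isotropic 3-space. The Pfaffian system expresses that $E$ moves within $Hom(E,F^\perp/E)$.

   The spaces $F$ form a six dimensional quadric, which carries the homogeneous rank three distribution $Hom(F,F^\perp/F)$. So the systems in question are the annihilators of the images of this distribution in the local quotients of the quadric by a vector field $a\in\mathfrak{so}_7$.

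Two questions remain. Do minimal rational curves realize the additional possibilities in Remark 2? And can a non-flat $M_a$ occur on a smooth Fano manifold of Picard number one?
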